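# Sums of element orders and the restricted Burnside problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a subgroup $H$ of a finite group $G$, let $\psi_H(G)$ be the sum, over all $x\in G$, of the least positive integer $n$ with $x^n\in H$. For $H=1$ this is the sum of element orders $\psi(G)$. We prove that $|G:H|$ is bounded in terms of $\psi_H(G)/|G|$ and the number of generators of $G$. In particular, for given $d$ and $c$, only finitely many $d$-generator finite groups satisfy $\psi(G)\le c|G|$. Thus the restricted Burnside problem still has a positive solution when the exponent is replaced by the average order, or even by the average cycle length in a faithful transitive action. We also show that a closed subgroup of a finitely generated profinite group is open whenever almost every element has a positive power in it.

## 1. Introduction

How much of a finite group $G$ is determined by the sum $\psi(G)$ of its element orders? H. Amiri, S.M. Jafarian Amiri and I.M. Isaacs [1] showed that the cyclic group $C_n$ is the only group of order $n$ at which $\psi$ is maximal. M. Herzog, P. Longobardi and M. Maj [7] found the exact bound $\psi(G)\le\frac7{11}\psi(C_n)$ for non-cyclic groups. Groups with large $\psi$ have since been studied in detail (see for example [3], [9] and [17]).

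Less is known when $\psi(G)$ is small. The average order $\psi(G)/|G|$ was used by A. Jaikin-Zapirain [10] to bound the number of conjugacy classes. Groups of average order less than $211/60$ are solvable [8], and those of average order less than $2.8$ are classified in [21]. On the other hand, E.I. Khukhro, A. Moretó and M. Zarrin [11] showed that the average order of a $p$-group can be smaller than any fixed positive power of its exponent.

Here we allow an arbitrary bound on the average order, and we work relative to an arbitrary subgroup. Following [18], for $H\le G$ put
$$o_H(x)=\min\{n\ge1: x^n\in H\},\qquad \psi_H(G)=\sum_{x\in G}o_H(x).$$
Thus $o_H(x)$ is the length of the cycle of $x$ through the point $H$ in the action on cosets. The principal result is as follows.

**Theorem 1.** *For all $d$ and $c$ there is a number $B(d,c)$ with the following property. If $G$ is a $d$-generator finite group, $H\le G$ and*
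$$\psi_H(G)\le c\,|G|,$$
*then $|G:H|\le B(d,c)$.*

The case $H=1$ gives:

**Corollary 2.** *For fixed $d$, we have $\psi(G)/|G|\to\infty$ as $|G|\to\infty$ among $d$-generator finite groups. In particular, the average order and the number of generators determine a finite group up to finitely many possibilities.*

With the exponent in place of the average order, Corollary 2 is the positive solution of the restricted Burnside problem, due to E. Zelmanov [22] and based on the reduction of P. Hall and G. Higman [6].

The next proposition shows that $d$ cannot be omitted, that the average cannot be replaced by any fixed quantile, and that the divergence in Corollary 2 is slower than every iterated logarithm.

**Proposition 3.**

1. *There are infinitely many finite groups with $\psi(G)<2|G|$.*
2. *For each prime $p$ there are infinitely many $2$-generator finite groups in which the proportion of elements of order $p$ is $1-1/p$.*
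3. *There are $2$-generator finite groups $G_k$ with $\psi(G_k)\le2^k|G_k|$ and $|G_{k+1}|>2^{|G_k|}$ for all $k\ge1$.*

Theorem 1 will be deduced from a stronger statement, in which the mean is replaced by any tail estimate.

**Theorem 4.** *Let $d\ge1$ and let $\tau=(\tau_n)$ be a sequence tending to $0$. Let $H$ be a subgroup of a $d$-generator finite group $G$. Suppose that, for every $n$, at most $\tau_n|G|$ elements satisfy $o_H(x)>n$. Then $|G:H|$ is bounded in terms of $d$ and $\tau$.*

**Corollary 5.** *Let $M$ be a closed subgroup of a finitely generated profinite group $G$. If almost every element of $G$, with respect to Haar measure, has a positive power in $M$, then $M$ is open. In particular, if almost every element has finite order, then $G$ is finite.*

Proof. The measure $\tau_n$ of $\{x:x,x^2,\dots,x^n\notin M\}$ tends to $0$. By Theorem 4, $|G:MN|$ is bounded as $N$ runs over the open normal subgroups. ∎

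**Corollary 6.** *For all $d$ and $n$ there is $\varepsilon>0$ with the following property. If $G$ is a $d$-generator finite transitive group, and the proportion of points moved by $x^n$ has average less than $\varepsilon$ over $x\in G$, then $x^n=1$ for all $x\in G$.*

Proof. Otherwise take counterexamples $G_i$, with point stabilizers $H_i$, whose averages are positive and tend to $0$. The $i$-th average is the proportion of $x\in G_i$ with $x^n\notin H_i$. Hence $\tau_m=\sup_i\Pr(o_{H_i}(x)>m)$ tends to $0$. By Theorem 4 the degrees are bounded, so only finitely many averages occur, a contradiction. ∎

When all elements have finite order, the last assertion of Corollary 5 is due to J.S. Wilson [19] and Zelmanov [23]. The measure of the set of torsion elements has been studied for branch pro-$p$ groups in [5] and for $p$-adic analytic groups in [12]. For regular actions, Corollary 6 is a theorem of A. Mann and C. Martínez [16]. The hypothesis of Theorem 1 concerns only a typical cycle of a typical element, so it does not directly provide an identity of $G$, even one holding with a fixed positive probability.

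The proof has two parts. For $p$-groups we work in a graded permutation module and apply Zelmanov's theorem on Lie algebras with a polynomial identity. The linearization used there is modelled on the treatment of coset identities by Wilson and Zelmanov [20]. The general case is an induction on cycle length, alternating between permutation actions and irreducible modules. It uses a counting idea of Hall and Higman [6], and a method of independent equations like that of M. Larsen and A. Shalev [13]. The classification of finite simple groups enters through Proposition 2.4 and Lemma 2.6. No explicit value of $B(d,c)$ is obtained.

## 2. Preliminary results

Groups act on the right. Subgroups of profinite groups are closed, and $\mu$ is normalized Haar measure. The *density* of $Y$ in $\Delta$ is $\mu(Y\cap\Delta)/\mu(\Delta)$. We write $\gamma_\infty(G)$ for the smallest normal subgroup with (pro)nilpotent quotient.

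A finitely generated profinite group $G$ has finitely many open subgroups of each index, and they are finitely generated. We fix a chain $G_1\ge G_2\ge\cdots$ of open normal subgroups with trivial intersection. If $Y\subseteq G$ is closed, then
$$\mu(YG_i\setminus Y)\to0. \tag{2.1}$$
Hence, if $\mu(Y)>0$, the largest density of $Y$ in a coset of $G_i$ tends to $1$.

We begin with pronilpotent groups. The following is Theorem 1.1 of [24].

**Proposition 2.1** (Zelmanov). *Let $L$ be a Lie algebra over a field, generated by $a_1,\dots,a_d$. If $L$ satisfies a polynomial identity and every commutator in the $a_j$, of weight at least $1$, is ad-nilpotent, then $L$ is nilpotent.*

**Proposition 2.2.** *Let $M$ be a subgroup of a finitely generated pronilpotent group $G$. If almost every element has a positive power in $M$, then $M$ is open.*

Proof. First let $G$ be a pro-$p$ group. Then almost every $x$ satisfies $x^n\in M$ for some power $n$ of $p$.

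Let $I$ be the augmentation ideal of $\mathbb F_p[[G]]$, let $A=\bigoplus_{j\ge0} I^j/I^{j+1}$, and put $D_j=G\cap(1+I^j)$. The $D_j$ are open normal subgroups with trivial intersection. The spaces $\mathcal L_j=\{g-1+I^{j+1}:g\in D_j\}$ are finite-dimensional, their sum $\mathcal L$ is a graded restricted Lie subalgebra of $A$, and $\mathcal L_1$ generates $A$ (see [4], Chapters 11 and 12).

Let $\omega$ be the point $M$ in the permutation module $\mathbb F_p[[M\backslash G]]$, and put
$$V=\bigoplus_{j\ge0}\omega I^j/\omega I^{j+1}=v_0A,$$
where $v_0$ is the image of $\omega$. It suffices to prove that $V$ is finite-dimensional. In that case the chain $\omega I^j$ stabilizes, necessarily at $0$, so the permutation module is finite.

*Step 1: linearization.* Fix $a\in\mathcal L_w$. It corresponds to a coset of $D_{w+1}$ in $D_w$. For some power $n$ of $p$, the set $\{x:x^n\in M\}$ meets this coset in positive measure. By (2.1), it has density greater than $1-2^{-n}$ in some subcoset $\Delta$ of some $D_{w_0}$, with $w_0>w$.

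Let $\mathcal K$ be the ideal $\bigoplus_{j\ge w_0}\mathcal L_j$. Let $s_r(a;b_1,\dots,b_r)$ be the coefficient of $t_1\cdots t_r$ in $(a+\sum t_jb_j)^n$, where the $t_j$ are central indeterminates. We claim that
$$v_0\,s_r(a;b_1,\dots,b_r)=0\qquad(r\ge0,\ b_j\in\mathcal K). \tag{2.2}$$

We may assume that $r\le n$ and that $b_j$ is represented by $h_j\in D_{w_j}$, with $w_j\ge w_0$. For $J\subseteq\{1,\dots,r\}$ let $h_J$ be the ordered product of the $h_j$ with $j\in J$. By the choice of $\Delta$, some $g\in\Delta$ satisfies $(gh_J)^n\in M$ for all $2^r$ sets $J$. Since $n$ is a power of $p$, it follows that
$$\omega\sum_J(-1)^{r-|J|}(gh_J-1)^n=0 .$$
Write $g=1+u_0$ and $h_j=1+u_j$. The alternating sum consists of those monomials of $((1+u_0)\cdots(1+u_r)-1)^n$ that involve each of $u_1,\dots,u_r$. The monomials of length $n$ involving each of them exactly once add up to $s_r(u_0;u_1,\dots,u_r)\in I^\nu$, where $\nu=(n-r)w+\sum w_j$. All the others lie in $I^{\nu+1}$, since $w_j>w\ge1$. This proves (2.2).

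*Step 2: $a$ acts nilpotently on $V$.* For $c\in\mathcal K$ we have
$$[s_r(a;b_1,\dots,b_r),c]=s_{r+1}(a;b_1,\dots,b_r,[a,c])+\sum_js_r(a;b_1,\dots,[b_j,c],\dots,b_r).$$
So the span of the elements $s_r$ in (2.2) is invariant under commutation with $\mathcal K$. It therefore annihilates the $\mathcal K$-submodule $U_0$ generated by $v_0$. In particular $U_0a^n=0$.

Choose a power $n'\ge n$ of $p$ with $z=a^{n'}\in\mathcal K$. Put $U_{-1}=0$ and $U_{t+1}=U_t+U_t\mathcal L$ for $t\ge0$. The formula $ubc=ucb+u[b,c]$, with $b\in\mathcal L$ and $c\in\mathcal K$, gives by induction
$$U_t\mathcal K\subseteq U_t,\qquad U_tz\subseteq U_{t-1}.$$
By the restricted Poincaré–Birkhoff–Witt theorem, $V=U_t$ for $t=(p-1)\dim\mathcal L/\mathcal K$. Hence $Vz^{t+1}=0$.

*Step 3: an identity.* Keep one choice of $a$, $n$ and $w_0$. The span of the elements
$$s_n(a;b_1,\dots,b_n)=\sum_{\pi\in S_n}b_{\pi(1)}\cdots b_{\pi(n)}\qquad(b_j\in\mathcal K)$$
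is invariant under commutation with all of $\mathcal L$. By (2.2) it annihilates $V$.

Let $L\subseteq\operatorname{End}(V)$ be the Lie algebra generated by the image of $\mathcal L_1$. Apply the formula $\operatorname{ad}(b^n)=(\operatorname{ad}b)^n$ to $b=\sum t_jb_j$ and compare the coefficients of $t_1\cdots t_n$. We find that $L$ satisfies
$$\sum_{\pi\in S_n}[y,c_{\pi(1)},\dots,c_{\pi(n)}]=0,\qquad\text{where } c_j=[y_{j,1},\dots,y_{j,w_0}].$$
This identity is non-trivial, because the associative monomial $y\,y_{1,1}y_{1,2}\cdots y_{n,w_0}$ has coefficient $1$.

By Step 2, all commutators in a basis of $\mathcal L_1$ act nilpotently on $V$, so they are ad-nilpotent in $L$. By Proposition 2.1, $L$ is nilpotent. Hence it is spanned by finitely many nilpotent operators. The ordered monomials in these operators span the image of $A$, so $V$ is finite-dimensional.

In general, $G=\prod G_{(p)}$ and $M=\prod M_{(p)}$ are the products of their Sylow subgroups, and we have shown that $M_{(p)}$ is open in $G_{(p)}$. If $M_{(p)}\ne G_{(p)}$ for infinitely many $p$, then $G$ maps onto an infinite product $\prod C_p$ with $M$ in the kernel. The torsion elements of that product form a countable set, of measure $0$, contrary to the hypothesis. ∎

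The next lemma will supply chief factors once the nilpotent case has been excluded.

**Lemma 2.3.** *Let $G$ be finite, $M\le G$ and $C\trianglelefteq G$, with $\gamma_\infty(C)\not\le M$. Then $G$ has a chief factor $K/L$, not centralized by $C$, such that $K\le C$ and $K\not\le ML$.*

Proof. Put $R=\gamma_\infty(C)$. Choose $L\le R$ normal in $G$ and maximal subject to $R\not\le ML$. We may assume that $L=1$. Let $K\le R$ be a minimal normal subgroup of $G$. Then $R=(M\cap R)K$, so $K\not\le M$.

Suppose that $[K,C]=1$. Then $K$ is an elementary abelian $p$-group and $R'R^p\le M$. By maximality $R'R^p=1$. Let $Q$ be the Hall $p'$-subgroup of the nilpotent group $C/R$. Then $R=[R,Q]\times C_R(Q)$. The second factor contains $K$, and $C$ acts on it as a $p$-group. Hence $[R,C]<R$, a contradiction. ∎

We now quote the required facts on simple groups. They are, in order, Theorem 4.5 of [13] for power words, Theorem 1.1 of [15], a consequence of the main theorem of [14], and the theorem completed in [2].

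**Proposition 2.4.** *Let $T$ be a non-abelian finite simple group.*

1. *There are constants $\epsilon_1\ge\epsilon_2\ge\cdots>0$ such that, if $|T|$ is large in terms of $n$ and $\alpha,\beta\in\operatorname{Aut}(T)$, then at most $|T|^{1-\epsilon_n}$ elements $y\in\alpha T$ satisfy $y^n=\beta$.*
2. *There is an absolute constant $c_0$ such that $S^m=T$ whenever $S$ is a normal subset with $|S|>1$ and $m\ge c_0\log|T|/\log|S|$.*
3. *If $T$ is of Lie type, is sufficiently large and is not $\mathrm{PSL}_2(q)$, then each non-identity element moves at least a third of the points in every non-trivial primitive action of $T$, and hence in every non-trivial transitive action.*
4. *$T$ is generated by two elements.*

**Lemma 2.5.** *For each $\epsilon>0$ there is an integer $r(\epsilon)$ with the following property. If $T$ is a non-abelian finite simple group and $Y\subseteq\operatorname{Aut}(T)$ satisfies $|Y|\ge|T|^\epsilon$, then $T$ is generated by $r(\epsilon)$ $T$-conjugates of elements $[t,y]$, with $t\in T$ and $y\in Y$.*

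Proof. Let $S$ be the set of all such conjugates, and write $T=\langle t_1,t_2\rangle$. An automorphism $y$ is determined by $[t_1,y]$ and $[t_2,y]$, so $|S|\ge|T|^{\epsilon/2}$. By Proposition 2.4(2), each $t_j$ is a product of $\lceil 2c_0/\epsilon\rceil$ elements of $S$. ∎

**Lemma 2.6.** *There is an absolute constant $0<\gamma<1/2$ with the following property. Let $X$ be almost simple with socle $T$, where $|T|$ is large in terms of $n$. If $N\le X$ does not contain $T$, then at least $\gamma|X|$ elements $x\in X$ satisfy $x^n\notin N$.*

Proof. Let $\nu(y)$ be the proportion of cosets of $N$ moved by $y$. The proportion to be estimated is the average of $\nu(x^n)$. So it suffices to bound $\nu(x^n)$ below by a positive absolute constant for at least half of all $x$.

Note that $T$ fixes no coset and that $\nu([t,y])\le2\nu(y)$. By Lemma 2.5,
$$|y^T|\ge|T|^{1/3}\quad\Longrightarrow\quad\nu(y)\ge\frac1{2r(1/3)}. \tag{2.3}$$

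Let $T$ be of Lie type. By Proposition 2.4(1), $y=x^n\neq1$ for at least half of all $x$. If $T=\mathrm{PSL}_2(q)$, then its proper subgroups have index at least $q$, so (2.3) applies. Otherwise Proposition 2.4(3), applied to some $[t,y]\ne1$ on each $T$-orbit, gives $\nu(y)\ge1/6$.

Let $T=A_m$. For $m/2<l\le m-2$, the probability that $x$ has an $l$-cycle is $1/l$. These probabilities have sum tending to $\log 2>1/2$. For such an $x$, the cycles of $y=x^n$ of length greater than $m/(2n)$ cover more than $m/2$ points, and there are fewer than $2n$ of them. Hence $|C_T(y)|\le m^{2n}\lfloor m/2\rfloor!\le|T|^{2/3}$ for large $m$, and (2.3) applies. ∎

If $V$ is a normal subgroup of a finite group, $x$ is an element of that group and $n\ge1$, put
$$\theta(v)=x^{-n}(xv)^n=v^{x^{n-1}}\cdots v^xv\qquad(v\in V). \tag{2.4}$$

**Lemma 2.7.** *Let $V=T_1\times\dots\times T_m$ be a non-abelian minimal normal subgroup, with $T_j\cong T$ simple. Choose $v\in V$ uniformly, and let $\theta_j$ be the coordinates of $\theta(v)$. Let $\ell$ be the length of the $\langle x\rangle$-orbit of $T_1$.*

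1. *If $\ell\mid n$ and $|T|$ is large in terms of $n$, then $\theta_1$ takes each value with probability at most $|T|^{-\epsilon_n}$.*
2. *Suppose that $\ell\ge n$. Let $S$ be a proper subgroup of $T_1$, or the graph of an isomorphism $T_1\to T_2$. Then $\theta_1$, respectively $(\theta_1,\theta_2)$, lies in a given left coset of $S$ with probability at most $2/3$.*

Proof. The coordinate $\theta_j$ depends only on the coordinates of $v$ in $\mathcal D_j=\{T_j^{x^{-t}}:0\le t<n\}$. If $\ell\ge n$, then each coordinate in $\mathcal D_1$ occurs exactly once in $\theta_1$, so $\theta_1$ is uniform.

(1) By this remark with $\ell$ in place of $n$, the element $(xv)^\ell$ induces a uniform element of a coset of $T_1$ in $\operatorname{Aut}(T_1)$. The $(n/\ell)$-th power of that automorphism is determined by $\theta_1$. Now apply Proposition 2.4(1).

(2) The first case follows from uniformity. In the second case the condition makes $\theta_1$ a function of $\theta_2$. If $\mathcal D_1\not\subseteq\mathcal D_2$, then varying a coordinate in $\mathcal D_1\setminus\mathcal D_2$ shows that the probability is $1/|T|$.

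Otherwise $\mathcal D_1=\mathcal D_2$, which forces $\ell=n$ and $T_2=T_1^{x^{-s}}$ with $0<s<n$. Write $\theta_1=ab$, where $b$ comes from the last $s$ factors in (2.4). Then $a$ and $b$ are independent and uniform in $T_1$, and $\theta_2=b^{x^{n-s}}a^{x^{-s}}$. So the condition has the form
$$(b^\beta)^{-1}(ca)\,b=a^\alpha,$$
with fixed $c\in T_1$ and $\alpha,\beta\in\operatorname{Aut}(T_1)$. For given $a$, the solutions $b$, if any, form a coset of the subgroup $\{b:b^\beta=(ca)b(ca)^{-1}\}$. This subgroup is proper for all but at most one $a$. Hence the probability is at most $1/2+1/|T|\le2/3$. ∎

We turn to linear groups. From now on modules are finite-dimensional and have open kernel. For an operator $f$ on a module $W$, and a group element $x$, write
$$\rho_W(f)=\frac{\operatorname{rank}f}{\dim W},\qquad \sigma_n(x)=1+x+\dots+x^{n-1}.$$
Note that $\rho_W([g,y]-1)\le2\rho_W(y-1)$.

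**Lemma 2.8.** *Let $W$ be an irreducible module for a profinite group $G$, and let $0\ne w\in W$. Let $\Delta\subseteq G$ be a non-empty open set invariant under conjugation. Then the average of $\rho_W(\sigma_n(x))$ over $\Delta$ is at most the density of $\{x:w\sigma_n(x)\ne0\}$ in $\Delta$.*

Proof. Choose a basis of $W$ inside the orbit of $w$. The density in question is the same for every basis vector. The rank of an operator is at most the number of basis vectors that it does not annihilate. ∎

**Lemma 2.9.** *Let $P\le\mathrm{GL}(U)$ be a finite primitive irreducible group over an algebraically closed field, and write $\rho=\rho_U$.*

1. *A nilpotent normal subgroup $F$ has class at most $2$, and $\rho(f-1)\ge1/2$ for $1\ne f\in F$.*
2. *A non-nilpotent normal subgroup $C$ contains some $E\trianglelefteq P$ such that $X=E/Z(E)$ is a chief factor of $P$ not centralized by $C$. If $X$ is non-abelian, then $E$ is a central product of quasisimple groups $S_1,\dots,S_m$, none of which fixes a non-zero vector.*

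*In the situation of (2), let $\Sigma=X\setminus\{1\}$ if $X$ is abelian, and $\Sigma=\{S_1,\dots,S_m\}$ otherwise. Let $y\in P$.*

3. *If $\rho(y-1)\le1/5$, then $y$ fixes every point of $\Sigma$.*
4. *Let $2\le l\le k$ and $|\Sigma|\ge8k^2$. If at most $|\Sigma|/(4k^2)$ points are fixed by at least one of $y,\dots,y^{l-1}$, then $\rho(\sigma_l(y))>6^{-k}$.*

Proof. By Clifford's theorem, normal subgroups of $P$ act homogeneously, and abelian normal subgroups are scalar.

(1) If $F$ had class $c\ge3$, then $\gamma_{c-1}(F)$ would be abelian, normal and non-scalar. So $F'\le Z(F)$, and $Z(F)$ is scalar. A non-scalar $f\in F$ is therefore conjugate to $\zeta f$ for some scalar $\zeta\ne1$, and its fixed space has dimension at most $\frac12\dim U$. The scalar case is clear.

(2) Choose $E\le C$ normal in $P$ and minimal subject to not lying in the hypercentre $Z_\infty(C)$. Put $D=E\cap Z_\infty(C)$. By minimality $E/D$ is a chief factor and $[E,C]=E$. So $E\le\gamma_\infty(C)$, which centralizes $Z_\infty(C)$. Since $Z(E)$ is scalar, we get $D=Z(E)$.

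If $X$ is non-abelian, then minimality gives $E'=E$, so $E$ is a central product of quasisimple groups $S_j$. As $E=S_jC_E(S_j)$ acts homogeneously, so does $S_j$. In particular it has no non-zero fixed vector.

(3) and (4), *for abelian $X$.* If $\rho(y-1)\le1/5$, then $\rho([e,y]-1)<1/2$ for all $e\in E$. So $y$ centralizes $E$ by (1), and (3) holds.

The commutator pairing on $X$ is non-degenerate with scalar values. Hence $|X|$ is prime to the characteristic, and the decomposition of $\operatorname{End}(U)$ into weight spaces for conjugation by $E$ is
$$\operatorname{End}(U)=\bigoplus_{eZ(E)\in X}e\operatorname{End}_E(U).$$
The element $y$ permutes these summands as it permutes $X$. Under the hypothesis of (4), all but a proportion $1/(2k^2)$ of them lie in cycles of length at least $l$. So the centralizer algebra of $y$ has dimension at most $(1/l+1/(2k^2))(\dim U)^2$.

That dimension equals $\sum\lambda_{\zeta,t}^2$, where $\lambda_{\zeta,t}$ counts the Jordan blocks of $y$ with eigenvalue $\zeta$ and size at least $t$. The nullity of $\sigma_l(y)$ is a sum of $l-1$ of the numbers $\lambda_{\zeta,t}$. By the Cauchy–Schwarz inequality,
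$$\bigl(1-\rho(\sigma_l(y))\bigr)^2\le(l-1)\Bigl(\frac1l+\frac1{2k^2}\Bigr)\le1-\frac1{2k}.$$
Thus $\rho(\sigma_l(y))\ge1/(4k)>6^{-k}$.

(3) and (4), *for non-abelian $X$.* The linear spans of the groups $S\in\Sigma$ are commuting full matrix algebras of degree at least $2$. They generate their tensor product, so $\rho$ is multiplicative on products of elements from distinct factors. In the span of $S$ choose an idempotent $\pi_S$ with $1/3\le\rho(\pi_S)\le1/2$. If $S^y\ne S$, then
$$2\rho(y-1)\ge\rho(\pi_S^y-\pi_S)=2\rho(\pi_S)(1-\rho(\pi_S))\ge4/9.$$
This proves (3).

For (4), choose $R_1,\dots,R_{l-1}\in\Sigma$ successively, so that the $2(l-1)$ points $R_j$ and $R_j^{y^j}$ are distinct. At each step at most $4k+|\Sigma|/(4k^2)<|\Sigma|$ choices are excluded. Put
$$\Pi=\prod_j\pi_{R_j},\qquad \Pi'=\prod_j\bigl(1-\pi_{R_j}^{y^j}\bigr).$$
The factors within each product commute, so $\Pi y^j\Pi'=y^j\Pi^{y^j}\Pi'=0$ for $0<j<l$. Hence $\Pi\sigma_l(y)\Pi'=\Pi\Pi'$, and $\rho(\sigma_l(y))\ge\rho(\Pi\Pi')\ge6^{1-l}$. ∎

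## 3. Proofs of the main results

Theorem 4 is proved first. Theorem 1 and Proposition 3 follow at the end of the section.

For a subgroup $M$ of a finitely generated profinite group $G$, put
$$Y_n(M)=\{x\in G:x^n\in M\}.$$
Call a sequence $(M_i)$ of subgroups *tight* if
$$\lim_{n\to\infty}\ \liminf_{i\to\infty}\ \mu(Y_{n!}(M_i))=1.$$
Tightness is preserved by passing to a subsequence and by enlarging the subgroups. We shall prove the following statement by induction on $k$. Infinite indices are allowed in it.

$Q(k)$: *In every finitely generated profinite group $G$, every tight sequence with $|G:M_i|\to\infty$ satisfies $\mu(Y_k(M_i))\to0$.*

The induction passes through a statement about modules.

**Proposition 3.1.** *Let $k\ge2$, and assume $Q(j)$ for all $j<k$. There is $\delta>0$, depending only on $k$, with the following property. Let $G$ be a finitely generated profinite group, and let $W_i$ be irreducible $G$-modules over finite fields. Suppose that $|G:C_G(W_i)|\to\infty$ and*
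$$\lim_{n\to\infty}\limsup_{i\to\infty}\int_G\rho_{W_i}(x^{n!}-1)\,d\mu=0. \tag{3.1}$$
*Then $\mu\{x:\rho_{W_i}(\sigma_k(x))\le\delta\}\to0$.*

Proof. Put
$$r=r(\epsilon_{2k}/2),\qquad\delta_0=\min\{6^{-k},1/(4r)\},\qquad\delta=\delta_0/(4k).$$
We may pass to subsequences freely, and we usually omit the index $i$. Extend scalars to the algebraic closure and replace $W$ by an irreducible constituent. The constituents are Galois conjugate, so the kernel and the relevant values of $\rho$ do not change.

Write $W=\operatorname{Ind}_P^GU$, with $U$ a primitive irreducible $P$-module. Then $W$ is the direct sum of the blocks $Ug$. The diagonal entry of $\sigma_k(x)$ at the block $U$ is
$$D(x)=\sum_{0\le j<k,\ x^j\in P}x^j|_U=\sigma_l(y)|_U.$$
Here $y=x^\ell$ is the least positive power of $x$ lying in $P$, and $l=\lceil k/\ell\rceil$. It suffices to show that
$$\mu\{x:\rho_U(D(x))\le\delta_0\}\to0. \tag{3.2}$$
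Indeed, by conjugation the same estimate then holds at every block. So, outside a set of measure $o(1)$, at least half of the diagonal entries have normalized rank greater than $\delta_0$. Select greedily at least a proportion $1/(2k-1)$ of these blocks, so that no $x^j$ with $0<j<k$ maps one selected block to another. The corresponding submatrix of $\sigma_k(x)$ is block diagonal, and hence $\rho_W(\sigma_k(x))>\delta$.

Suppose that $|G:P_i|\to\infty$. An element $g$ moves at most a proportion $2\rho_W(g-1)$ of the blocks, so $(P_i)$ is tight by (3.1). By the statements $Q(j)$, we have $D(x)=1$ outside a set of measure $o(1)$, and (3.2) holds.

We may therefore assume that $P$ does not depend on $i$. Then its image $\bar P$ in $\mathrm{GL}(U)$ has order tending to infinity. For $n\ge|G:P|$ we have $x^{n!}\in P$ for all $x\in G$, and (3.1) gives
$$\lim_{n\to\infty}\limsup_{i\to\infty}\mu\{x:\rho_U(x^{n!}-1)>1/5\}=0. \tag{3.3}$$

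Suppose that a fixed $G_j\le P$ has nilpotent image $F$ in $\bar P$ for infinitely many $i$. By (3.3) and Lemma 2.9(1), there is $n$ such that, for all large such $i$, more than half of the elements of $F$ satisfy $f^n=1$. Each element of $F$ is then a product of two of these. As $F$ has class at most $2$, its exponent divides $2n$. It also has a bounded number of generators, so $|F|$ and $|\bar P|$ are bounded, a contradiction.

Passing to a subsequence, we may thus assume that $G_i$ has non-nilpotent image in $\mathrm{GL}(U_i)$. Apply Lemma 2.9(2) to this image, obtaining $E$, $X$ and $\Sigma$. Since $G_i$ does not centralize $X$, we have $|P:C_P(X)|\to\infty$.

*Suppose first that $X$ is abelian, or that $X=T^m$ is non-abelian with $m\to\infty$.* The least length of a $P$-orbit on $\Sigma$ tends to infinity. In the abelian case this holds because every orbit generates $X$, so that $P/C_P(X)$ acts faithfully on it.

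By (3.3) and Lemma 2.9(3), the stabilizers in $P$ of any sequence of points $\xi_i\in\Sigma_i$ form a tight sequence in $G$. Hence $Q(j)$ gives
$$\max_{\xi\in\Sigma}\mu(Y_j(P_\xi))\to0\qquad(0<j<k).$$
By Markov's inequality, outside a set of measure $o(1)$, either $l=1$ or the hypothesis of Lemma 2.9(4) holds. This proves (3.2).

*Suppose now that $X=T^m$ is non-abelian with $m$ bounded.* Then $|T|\to\infty$. Identify $T$ with $S_1/Z(S_1)$, and let $P_1$ be the stabilizer of $S_1$ in $P$. By Lemma 2.9(3), the elements $z\in P$ with $\rho_U(z-1)\le\delta_0$ lie in $P_1$. Let $Y\subseteq\operatorname{Aut}(T)$ be the set of automorphisms that they induce.

If $|Y|\ge|T|^{\epsilon_{2k}/2}$, then by Lemma 2.5 the perfect group $S_1$ is generated by $r$ elements $s$ with $\rho_U(s-1)\le2\delta_0$. Since $2r\delta_0<1$, it fixes a non-zero vector, which is false. Hence
$$|Y|<|T|^{\epsilon_{2k}/2}. \tag{3.4}$$

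Let $N$ be the core of $P_1$ in $G$. It has bounded index, so it contains $G_i$ for large $i$. Thus, with $C=C_N(T)$, the group $N/C$ is almost simple with socle $T$. Let $C_0$ be the core of $C$ in $G$, and let $V\le N/C_0$ be a minimal normal subgroup of $G/C_0$. Its image in $N/C$ is non-trivial. So $V$ is non-abelian, one simple factor $T_1$ of $V$ maps onto the socle, and the other factors map trivially. The group $P_1$ normalizes $T_1$ and acts on it as on $T$.

Apply Lemma 2.7(1) in each coset of $V$. For $n\le2k$, $\beta\in\operatorname{Aut}(T)$ and large $i$, we obtain
$$\mu\{x:x^n\text{ lies in }P_1\text{ and induces }\beta\}\le|T|^{-\epsilon_{2k}}. \tag{3.5}$$

Now suppose that $\rho_U(D(x))\le\delta_0$. Then $l\ge2$ and $n=\ell l<2k$. Also $x^n-1=(y-1)D(x)$ on $U$, so $x^n$ induces an element of $Y$. By (3.4) and (3.5), the measure in (3.2) is at most $2k|T|^{-\epsilon_{2k}/2}$, which tends to $0$. ∎

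**Proposition 3.2.** *The statement $Q(k)$ holds for all $k\ge1$.*

Proof. The statement $Q(1)$ is clear. Let $k\ge2$ and assume $Q(j)$ for $j<k$. Suppose that $(M_i)$ is tight, that $|G:M_i|\to\infty$, and that $\mu(Y_k(M_i))\ge\eta>0$ for all $i$. We pass to subsequences and discard finitely many terms without further comment.

*Step 1: choice of chief factors.* By a diagonal argument, we may assume that there is a subgroup $M$ with $M_iG_j=MG_j$ for all $i\ge j$. Then, for each $n$,
$$\mu(Y_n(M))=\lim_j\mu(Y_n(MG_j))\ge\limsup_i\mu(Y_n(M_i)).$$

*Case I: $M$ has infinite index.* By the last inequality, we may replace every $M_i$ by $M$, and almost every element has a positive power in $M$. Proposition 2.2, applied to $G_i/\gamma_\infty(G_i)$, shows that $\gamma_\infty(G_i)\not\le M$. Lemma 2.3, applied in a suitable finite quotient, gives a chief factor $V_i=K_i/L_i$, with $L_i$ open, such that $K_i\le G_i$ and $K_i\not\le ML_i$. This factor is not centralized by $G_i$. Hence $|G:C_G(V_i)|\to\infty$, and so $|V_i|\to\infty$.

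We record a consequence of (2.1). Let $\Delta_i$ be a union of cosets of $K_i$, in each of which $Y=Y_n(M)$ has density at most $2/3$. Then
$$\mu(Y\cap \Delta_i)\le2\mu(YG_i\setminus Y)\to0. \tag{3.6}$$

*Case II: $M$ is open.* Let $N$ be its core and put $e=|G:N|$. For large $i$ we have $M_iG_i=M$ and $M_i\neq M$. Enlarge $M_i$ to a maximal open subgroup of $M$. It does not contain $G_i$, so its index still tends to infinity.

Let $L_i$ be the core of $M_i$ in $G$. Then $L_i<N$. Choose a chief factor $V_i=K_i/L_i$ with $K_i\le N$. Then $M=M_iK_i$, and again $|V_i|\to\infty$.

In both cases $S=(M_iL_i\cap K_i)/L_i$ is a proper subgroup of $V=V_i$. Define $\theta$ by (2.4) in $G/L_i$. The following observation will be used throughout:

$(*)$ *For fixed $x$ and $n$, the elements $\theta(v)$ with $(xv)^n\in M_iL_i/L_i$ all lie in one left coset of $S$.*

*Step 2: the $V_i$ are abelian.* Let $\Lambda\ne0$ be the annihilator of $S$ in the dual module $V^*$ over the prime field. In additive notation, $\theta(v)=v\sigma_n(x)$. By duality, and since $\sigma_n(x^{-1})=\sigma_n(x)x^{1-n}$, the image of $\theta$ in $V/S$ has order $|\Lambda\sigma_n(x)|$. By $(*)$,
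$$\text{the density of }Y_n(M_i)\text{ in }xK_i\text{ is at most }|\Lambda\sigma_n(x)|^{-1}. \tag{3.7}$$

Let $\delta$ be as in Proposition 3.1. In each of the two cases we prove the following assertions.

(a) $\lim_n\limsup_i\int_G\rho_{V^*}(\sigma_{n!}(x))\,d\mu=0$.

(b) There are a fixed open subgroup $G^\circ$ and $G^\circ$-composition factors $W_i$ of $V_i^*$ such that $\mu\{x\in G^\circ:\rho_{W_i}(\sigma_k(x))\le\delta\}$ is bounded away from $0$.

In Case I choose $0\ne\lambda\in\Lambda$. By (3.6) and (3.7), for each $n$,
$$\mu\{x\in Y_n(M):\lambda\sigma_n(x)\ne0\}\to0. \tag{3.8}$$
Together with Lemma 2.8 for $\Delta=G$, this gives (a).

By (2.1), $Y_k(M)$ has density greater than $1-\delta/4$ in a coset $aN$ of some open normal subgroup $N$. Put $G^\circ=\langle a\rangle N$. Let $W$ be an irreducible quotient of the $G^\circ$-submodule generated by $\lambda$. The image of $\lambda$ in $W$ is non-zero, and $aN$ is invariant under conjugation by $G^\circ$. By (3.8) and Lemma 2.8, the average of $\rho_W(\sigma_k(x))$ over $aN$ is eventually at most $\delta/2$. This gives (b).

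In Case II, $S$ is normalized by $M_iK_i=M$, so $\Lambda$ is $N$-invariant. By (3.7), all $x\in Y_n(M_i)$ outside a set of measure at most $1/\log|V|$ satisfy $|\Lambda\sigma_n(x)|\le\log|V|$. For these $x$,
$$\dim\Lambda\sigma_n(x)\le\frac{\log\log|V|}{\log|V|}\dim V. \tag{3.9}$$
Since $V^*$ is a sum of at most $e$ translates of $\Lambda$, invariance of $\mu$ under conjugation yields
$$\int_G\rho_{V^*}(\sigma_n(x))\,d\mu\le e\bigl(1-\mu(Y_n(M_i))\bigr)+o(1).$$
This gives (a).

We may assume that a fixed coset $aN$ meets every $Y_k(M_i)$ in measure at least $\eta/e$. Put $G^\circ=\langle a\rangle N$. The space $\sum_{0\le t<e}\Lambda x^t$ is the same $G^\circ$-module for all $x\in aN$. Let $W$ be an irreducible submodule of it. For $x\in aN$ we have $\dim W\sigma_k(x)\le e\dim\Lambda\sigma_k(x)$, while $\dim W\ge(\dim V)/e$. So (3.9) gives (b).

In both cases Clifford's theorem gives $\dim W\ge(\dim V)/|G:N|$. Since $x^n-1=(x-1)\sigma_n(x)$, assertion (a) implies (3.1) for $G^\circ$ and the $W_i$.

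Moreover, $|G^\circ:C_{G^\circ}(W_i)|\to\infty$. Otherwise some fixed $G_j$ acts trivially on infinitely many $W_i$, and hence, by Clifford's theorem, on the corresponding $V_i^*$. These modules then have bounded dimension, so their characteristics tend to infinity. For fixed $n$ and $x\in G_j$, the operator $\sigma_{n!}(x)$ is multiplication by $n!$, which is eventually invertible. This is contrary to (a).

Thus Proposition 3.1 applies to $G^\circ$, and it contradicts (b).

We may now assume that $V=T_1\times\dots\times T_m$, with $T_j\cong T$ non-abelian simple. A subdirect product of non-abelian simple groups is a direct product of diagonal subgroups. So, after renumbering, either the projection of $S$ to $T_1$ is proper, or its projection to $T_1\times T_2$ is the graph of an isomorphism. Accordingly put $J=\{T_1\}$ or $J=\{T_1,T_2\}$, and call the projection $S_J$.

*Step 3: $m$ is bounded.* Then $|T|\to\infty$, and we may assume that the kernel $C$ of the action of $G$ on the factors is independent of $i$. It contains $K_i$. By tightness there is $n$ such that $Y_n(M_i)$ has density greater than $1-\gamma$ in $C$ for all large $i$, where $\gamma$ is given by Lemma 2.6.

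Suppose that $1\ne S_J<T_1$. Then $M_i\cap C$ normalizes $S_J$, but $T_1$ does not. This contradicts Lemma 2.6, applied to the image of $C$ in $\operatorname{Aut}(T_1)$ and the normalizer of $S_J$ in it.

Otherwise $S_J$ is trivial or is the graph of an isomorphism. For $x\in C$, the coordinates of $\theta(v)$ are independent. By $(*)$ and Lemma 2.7(1), the density of $Y_n(M_i)$ in $C$ is at most $|T|^{-\epsilon_n}$, again a contradiction.

*Step 4: $m\to\infty$.* Let $\ell(x)$ be the length of the $\langle x\rangle$-orbit of $T_1$. We claim that, for every $n$,
$$\mu\{x\in Y_n(M_i):\ell(x)\ge n\}\to0. \tag{3.10}$$
In Case I this follows from $(*)$, Lemma 2.7(2) and (3.6).

In Case II, the group $M_i$ has the same orbits on the factors as $M=M_iK_i$, so each orbit has length at least $m/e$. Since $M_i$ normalizes $S$, every $J^g$ with $g\in M_i$ has the property required of $J$. Let $\phi(x)$ be the proportion of $g\in M_i$ for which the $\langle x\rangle$-orbit of $T_1^g$ has length at least $n$. The function $\phi$ is constant on cosets of $K_i$. As $Y_n(M_i)$ is invariant under conjugation by $M_i$, the measure in (3.10) equals $\int_{Y_n(M_i)}\phi\,d\mu$.

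Fix a positive integer $s$, and suppose that $\phi(x)\ge1/s$ and $m>8ns^2e$. Choose $g_1,\dots,g_s\in M_i$ successively, subject to two conditions. First, the orbit of $T_1^{g_j}$ has length at least $n$. Second, $J^{g_j}$ avoids all the sets $J^{g_hx^t}$ with $h<j$ and $|t|<n$. At most $4ns$ factors are forbidden, so the second condition excludes a proportion at most $8nse/m<1/s$ of $M_i$. Hence the choice is possible.

The projections of $\theta(v)$ to the sets $J^{g_j}$ depend on disjoint sets of coordinates of $v$. By $(*)$ and Lemma 2.7(2), the density of $Y_n(M_i)$ in $xK_i$ is at most $(2/3)^s$. So the integral is eventually at most $1/s+(2/3)^s$. Since $s$ is arbitrary, (3.10) follows.

Now put $P_i=N_G(T_1)$, a subgroup of index $m\to\infty$. By (3.10), with $n!$ in place of $n$,
$$\liminf_i\mu(Y_{(n!)!}(P_i))\ge\liminf_i\mu(Y_{n!}(M_i)),$$
so $(P_i)$ is tight. By (3.10) with $n=k$,
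$$\sum_{j=1}^{k-1}\mu(Y_j(P_i))\ge\eta-o(1).$$
This contradicts the induction hypothesis, and the proposition is proved. ∎

*Proof of Theorem 4.* Suppose that pairs satisfying the hypothesis exist with index tending to infinity. Pull the subgroups back to the free profinite group of rank $d$. We obtain open subgroups $M_i$, with index tending to infinity, such that
$$\mu(Y_{n!}(M_i))\ge1-\tau_n\qquad\text{for all }i\text{ and }n.$$
Thus $(M_i)$ is tight. By Proposition 3.2, $\mu(Y_{n!}(M_i))\to0$ for every $n$. This is impossible once $\tau_n<1$. ∎

*Proof of Theorem 1.* If $\psi_H(G)\le c|G|$, then at most $(c/n)|G|$ elements satisfy $o_H(x)>n$. Apply Theorem 4 with $\tau_n=c/n$. ∎

*Proof of Proposition 3.* For (1), take the elementary abelian $2$-groups. For (2), take the Frobenius groups $C_q\rtimes C_p$, where $q\equiv1\pmod p$ is prime.

For (3), let $F_0$ be free of rank $2$, let $F_{k+1}$ be generated by the squares in $F_k$, and put $G_k=F_0/F_k$. The exponent of $G_k$ divides $2^k$. By Schreier's formula $F_k$ has rank $|G_k|+1$, so $|G_{k+1}|=2^{|G_k|+1}|G_k|$. ∎
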